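\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\ES}{ES}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\lac}{\mathrm{lac}}
\newcommand{\eps}{\varepsilon}
\newcommand{\case}[1]{\medskip\noindent\underline{Case #1:}}

\begin{document}

\title{On the growth of higher-order Erd\H{o}s--Szekeres numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A planar point set is $k$-monotone if all its $k$th divided differences have the same sign, and $\ES_k(n)$ is the number of points in general position needed to force a $k$-monotone subset of size $n$. Eli\'a\v{s} and Matou\v{s}ek determined the order of this function for $k=3$ and asked about larger $k$. We settle the first open case by proving that $\ES_4(n)=2^{2^{\Theta(n\log n)}}$. For $k\geq5$ we show that $\log\log\ES_k(n)$ lies between $n^{\lfloor (k-1)/4\rfloor}$ and $n^{\lfloor (k-1)/2\rfloor}\log n$, up to constant factors. Thus the exponent at the top of the tower grows linearly with $k$.
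\end{abstract}

\maketitle

\section{Introduction}

Logarithms are in base $2$, and $X^{(r)}$ is the family of $r$-element subsets of $X$. By a \emph{point set} we mean a finite subset of the plane in which no two points have the same $x$-coordinate. Point sets are ordered from left to right, and $X<Y$ means that all of $X$ is to the left of $Y$. Towers are written as $t_0(x)=x$ and $t_{i+1}(x)=2^{t_i(x)}$.

The \emph{$k$th divided difference} of a point set $K$ of size $k+1$ is
\begin{align}\label{eq:dd}
\Delta_k(K)=\sum_{p\in K}\frac{y(p)}{\prod_{q\in K\setminus\{p\}}(x(p)-x(q))}.
\end{align}
A point set $P$ is \emph{$k$-monotone} if $\Delta_k\geq0$ on all of $P^{(k+1)}$ or $\Delta_k\leq 0$ on all of $P^{(k+1)}$. It is \emph{$k$-generic} if $\Delta_k$ has no zero on $P^{(k+1)}$. The number $\ES_k(n)$ is the least $N$ such that every $k$-generic set of $N$ points has a $k$-monotone subset of size $n$.

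The cases $k=1,2$ are the theorems of Erd\H{o}s and Szekeres \cite{ES} on monotone subsequences and on cups and caps:
\begin{align}\label{eq:ES}
\ES_1(n)=(n-1)^2+1,\qquad \ES_2(n)=\binom{2n-4}{n-2}+1.
\end{align}
The general function was introduced by Eli\'a\v{s} and Matou\v{s}ek \cite{EM}, and it has recently reappeared in work of Chen and Pohoata \cite{CP}. It was shown in \cite{EM} that
\begin{align*}
\ES_3(n)=t_2(\Theta(n))\qquad\text{and}\qquad \ES_k(n)\leq t_{k-1}(O(n))\quad\text{for } k\geq4.
\end{align*}

The first open problem of \cite{EM} is to find the order of $\ES_k(n)$ for $k\geq 4$, and Bukh and Matou\v{s}ek \cite{BM} single out the case $k=4$. The guess offered in \cite{EM} is $t_{k-1}(\Theta(n))$, with the caveat that a better upper bound might exist. A tower of this height is the correct answer for the abstract version of the problem \cite{Ba}, and also for order types in $\mathbb R^k$ \cite{Suk,EMRS,BMP}. The general theorems on semialgebraic relations \cite{CFPSS,BM,AT} do not decide the question, because the relation here is planar and its arity and degree grow with $k$. As far as we know, the only lower bound available for $k\geq4$ was $t_2(\Omega(n))$, inherited from $k=3$. We show that for $k=4$ neither of the known bounds is the truth.

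\begin{theorem}\label{th:four}
There are constants $c,C>0$ such that
\begin{align*}
t_2(cn\log n)\leq \ES_4(n)\leq t_2(Cn\log n)
\end{align*}
for all sufficiently large $n$.
\end{theorem}

For larger $k$, the top of the tower eventually exceeds every fixed power of $n$.

\begin{theorem}\label{th:general}
For every $k\geq5$ there are constants $c,C>0$ such that
\begin{align*}
t_2\big(cn^{\lfloor (k-1)/4\rfloor}\big)\leq \ES_k(n)\leq t_2\big(Cn^{\lfloor (k-1)/2\rfloor}\log n\big)
\end{align*}
for all sufficiently large $n$. For odd $k$ the factor $\log n$ can be omitted. Moreover, $\ES_k(n)\geq t_2(cn\log n)$.
\end{theorem}

For $k\geq5$ this determines the exponent of $n$ only up to a factor of about $2$, and we leave its exact value open.

The upper bounds go through a special family of point sets. Call $\{p_1,\ldots,p_N\}$ \emph{lacunary} if $x(p_1)>0$ and $x(p_{i+1})\geq2x(p_i)$ for all $i$. Let $\ES^{\lac}_k(n)$ be defined like $\ES_k(n)$, but for lacunary sets only. The following reduction combines the argument of Erd\H{o}s and Rado \cite{ER} with the passage to fast-growing sequences used in \cite{BM}.

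\begin{proposition}\label{prop:lac}
For $k\geq2$ there is a constant $C$ such that $\log\ES_k(n)\leq C\big(\ES^{\lac}_{k-1}(n)\big)^k$ for all $n>k$.
\end{proposition}

For lacunary sets we can lower the order by two at the cost of a single power $O(n)$.

\begin{theorem}\label{th:lac}
For $r\geq3$ there is a constant $C$ such that $\ES^{\lac}_r(n)\leq\big(\ES^{\lac}_{r-2}(n)\big)^{Cn}$ for all $n>r$.
\end{theorem}

Our lower bounds are stepping-up constructions in the tradition of \cite{EHR}, and the general one uses the language of auxiliary trees and combs from Sales \cite{Sa} and resembles a scheme devised in that paper for daisies. There the location of the petal inside an edge is unknown. The color of an edge is therefore a sum over the maximal combs of its auxiliary tree, arranged so that only one summand matters. The analysis rests on a dichotomy: a large part of the set of petals forms either a closed interval or the teeth of a comb. In our setting the unknown is the block of levels in which a monotone set is concentrated. We define the $y$-coordinate as a sum over all blocks, arranged so that one summand decides the sign of a divided difference, and we apply a similar dichotomy to the blocks. Placing flattened clusters along polynomial curves is an idea from \cite{EM}, and the geometric encoding of stepping-up comes from \cite{CFPSS,EMRS}. An exponent growing linearly with the arity was found earlier for semilinear relations by Jin and Tomon \cite{JT}.

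Section~\ref{sec:trees} collects what we need about divided differences and trees. Section~\ref{sec:sets} proves the lower bound for $k=4$ and describes the general construction, whose signs are computed in Section~\ref{sec:signs}. In Section~\ref{sec:pre} we extract well-structured subsets, for both the lower and the upper bounds. The proofs are completed in Section~\ref{sec:main}.

\section{Divided differences and auxiliary trees}\label{sec:trees}

For a function $f$ on $K$, we write $\Delta_r(K;f)$ for \eqref{eq:dd} with $f$ in place of $y$. The following properties are standard.

\begin{fact}\label{fact:dd}
\leavevmode
\begin{enumerate}
\item[(a)] If $f=\psi(x)$, where $\psi$ is smooth on the interval spanned by $x(K)$, then $\Delta_r(K;f)=\psi^{(r)}(\xi)/r!$ for some $\xi$ in this interval. In particular, polynomials of degree less than $r$ contribute $0$.
\item[(b)] If $|U|=r$, then $\Delta_r(U\cup\{q\})-\Delta_r(U\cup\{p\})=(x(q)-x(p))\Delta_{r+1}(U\cup\{p,q\})$.
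\item[(c)] For $p\notin U$ put $y_U(p)=\Delta_{|U|}(U\cup\{p\})$. Then $\Delta_r(K;y_U)=\Delta_{r+|U|}(K\cup U)$ for $K$ disjoint from $U$. Moreover, there is a polynomial $\pi$ of degree less than $|U|$ with
\[
y(p)=\pi(x(p))+y_U(p)\prod_{q\in U}(x(p)-x(q))\qquad\text{for all }p\notin U.
\]
\end{enumerate}
\end{fact}

Part (a) of the next proposition is an easy planar relative of a result in \cite{BMP}.

\begin{proposition}\label{prop:half}
Let $H=\{p_1,\ldots,p_N\}$ be $(r+1)$-monotone.
\begin{enumerate}
\item[(a)] The first or the last $\lfloor N/2\rfloor$ points of $H$ form an $r$-monotone set.
\item[(b)] If $H$ is also $r$-monotone, then $|\Delta_r(\{p_t,\ldots,p_{t+r}\})|$ is a monotone function of $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that $\Delta_{r+1}\geq0$. By Fact~\ref{fact:dd}(b), replacing a point of an $(r+1)$-tuple by a point further to the right does not decrease $\Delta_r$. This gives (b). It also shows that $\Delta_r(K)\leq\Delta_r(K')$ whenever $K<K'$. So if some tuple in the first half is positive, then all tuples in the second half are positive, and (a) follows.
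\end{proof}

A set that is not $k$-monotone keeps this property under small perturbations, and a generic perturbation is $k$-generic. Hence, to prove $\ES_k(n)>N$, it suffices to find any set of $N$ points with no $k$-monotone subset of size $n$. By Proposition~\ref{prop:half}(a), the same set shows that
\begin{align}\label{eq:up}
\ES_{k+i}(2^in)>N\qquad\text{for all }i\geq0.
\end{align}

Now let $J$ be a finite ordered set, whose elements we call \emph{levels}. We regard $\{0,1\}^J$ as the set of leaves of a binary tree. For distinct leaves, $\delta(\alpha,\beta)$ is the first level at which they differ. The \emph{auxiliary tree} of a set $H$ of leaves consists of $H$ and the vertices at which the paths to $H$ branch. Each branching vertex splits its descendants in $H$ into a left and a right side.

\begin{definition}
A sequence of leaves $(\alpha^0,\ldots,\alpha^r)$ is a \emph{comb} if there are levels $j_0<\ldots<j_{r-1}$ such that $\delta(\alpha^t,\alpha^{t'})=j_t$ whenever $t<t'$. For $t<r$ we call $\alpha^t$ the \emph{tooth} at level $j_t$. Its \emph{side} is $\tau_t=1$ if $\alpha^t_{j_t}=0$, and $\tau_t=-1$ otherwise. The leaf $\alpha^r$ is the \emph{tip}.
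\end{definition}

Any set of teeth of a comb, together with the tip, is again a comb. If we start at the root of an auxiliary tree, take one leaf from the smaller side and continue in the larger side, we obtain the following.

\begin{fact}\label{fact:comb}
Every set of at least $2^r$ leaves contains a comb with $r$ teeth. If each branching vertex of the auxiliary tree of $H$ has a side with at most $w$ leaves, then $H$ contains a comb with at least $|H|/w$ leaves.
\end{fact}

\section{Stepping-up and our point sets}\label{sec:sets}

\subsection{The fourth order}

Let $L(Q)$ be the largest size of a subset of $Q$ that is simultaneously $2$-, $3$- and $4$-monotone.

\begin{lemma}\label{lem:four}
For every point set $Q$ and every $R\geq1$ there is a point set $P$ with
\[
|P|=|Q|^R\qquad\text{and}\qquad L(P)\leq\max\{2R+1,\,L(Q)+2\}.
\]
\end{lemma}

\begin{proof}
Let $\ell_i=\eps^{5^i}$, and let $P$ consist of all sums
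\[
\sum_{i=1}^R\big(\ell_iu_i,\ \ell_i^{5/2}u_i+\ell_i^4v_i\big)\qquad\text{with }(u_i,v_i)\in Q .
\]
Asymptotic notation refers to $\eps\to0$ with $Q$ and $R$ fixed. The \emph{layer} of a pair of points of $P$ is the first index $i$ at which their summands differ. A pair of layer $i$ has horizontal distance $\Theta(\ell_i)$ and slope $(1+o(1))\ell_i^{3/2}$. In particular, $P$ is a point set of size $|Q|^R$.

Let $H\subseteq P$ be $2$-, $3$- and $4$-monotone, and list the layers of its consecutive pairs from left to right. The slopes of these pairs are monotone, so the list is monotone. Reflection in the origin replaces $Q$ by $-Q$ and preserves $L$, so we may assume that the list is nondecreasing.

Consider a \emph{run}, that is, an interval of $H$ whose consecutive pairs all have the same layer $i$. Its points share their first $i-1$ summands and have distinct $i$th summands. After a translation they have the form $(\ell_iu',\ \ell_i^{5/2}u'+\ell_i^4v')$ with $(u',v')=(u_i,v_i)+o(1)$. Hence, for $r\geq 2$ and a tuple $K$ in the run,
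\begin{align}\label{eq:run}
\Delta_r(K)=\ell_i^{4-r}\big(\Delta_r(K')+o(1)\big),
\end{align}
where $K'$ is the corresponding tuple in $Q$. It follows that a run has at most $L(Q)$ points.

Write $\Delta_2(i,i')$ for the divided difference of three consecutive points of $H$ whose two pairs have layers $i\leq i'$, and define $\Delta_3(i,i',i'')$ in the same way. From \eqref{eq:run} and Fact~\ref{fact:dd}(b) we obtain
\[
\Delta_2(i,i')=\begin{cases}-\Theta(\ell_i^{1/2}),& i<i',\\ O(\ell_i^2),& i=i',\end{cases}
\qquad
\Delta_3(i,i',i'')=\begin{cases}+\Theta(\ell_i^{-1/2}),& i<i',\\ -\Theta(\ell_i^{-1/2}),& i=i'<i'',\\ O(\ell_i),& i=i'=i''.\end{cases}
\]

If no layer occurs three times in the list, then $|H|\leq2R+1$. So suppose that $i$ occurs at least three times. It is enough to exclude the two cases below, since then $H$ has at most two points outside the run of $i$.

\case{1} Two entries follow the last occurrence of $i$.

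The list contains consecutive entries $i,i,i',i''$ with $i<i'\leq i''$. The three corresponding values of $|\Delta_2|$ are $O(\ell_i^2)$, $\Theta(\ell_i^{1/2})$ and $O(\ell_{i'}^{1/2})$. They rise and then fall, contrary to Proposition~\ref{prop:half}(b).

\case{2} Two entries precede the first occurrence of $i$.

The list contains consecutive entries $i'',i',i,i,i$ with $i''\leq i'<i$. If $i''=i'$, then the first two corresponding values of $\Delta_3$ have opposite signs, which is impossible. If $i''<i'$, then the three values of $|\Delta_3|$ are $\Theta(\ell_{i''}^{-1/2})$, $\Theta(\ell_{i'}^{-1/2})$ and $O(\ell_i)$. Again they rise and then fall.
\end{proof}

\subsection{Overview of the general construction}

Each application of Lemma~\ref{lem:four} multiplies $\log|Q|$ by $R$. A monotone set either spreads over many layers, and then it has size $O(R)$, or it is concentrated in one layer and has at most two other points. To gain more, we organize the levels of the tree into a second binary tree, of depth $n^m$, and call its nodes blocks. After every $n^{\nu-1}$ steps down this tree we add polynomials of two further degrees, one low and one high. They ensure that a monotone comb with many teeth in one block has few teeth before or after it within the last $n^{\nu-1}$ steps. All the degrees are odd, which makes the argument work for teeth on either side.

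\subsection{A variant of stepping-up}\label{subsec:constr}

Fix $m\geq1$ and $n\geq2$, and put $D=n^m$ and $\mu=2m+\frac12$. Let $J=\{0,1\}^D$ in lexicographic order. A \emph{block of depth $h$} is the set of levels with a given prefix of length $h$. For $h\geq1$, its \emph{rank} is the largest $\nu\leq m$ such that $n^{\nu-1}$ divides $h$. Set
\[
g_h=(100m)^{2(D-h)},\qquad d_h=\frac{g_h}{100m},\qquad \lambda(j)=\sum_{h=1}^Dj_hg_h,\qquad \ell_j=\eps^{\lambda(j)} .
\]
Then $\lambda$ is increasing, and every block $B$ of depth $h\geq1$ satisfies
\begin{align}\label{eq:gaps}
\mu|\lambda(j)-\lambda(j')|\leq \frac{d_h}{20}\quad(j,j'\in B),\qquad\quad |\lambda(j)-\lambda(j')|\geq \frac{g_h}2\quad(j\in B,\ j'\notin B).
\end{align}
From now on, asymptotic notation refers to $\eps\to0$ with $m$ and $n$ fixed. Note that $\ell_{j'}=o(\ell_j)$ for $j<j'$.

For $1\leq\nu\leq m$ define the \emph{low degree} $a_\nu=2m+1-2\nu$ and the \emph{high degree} $b_\nu=2m-1+2\nu$. Thus
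\[
1=a_m<\ldots<a_1=2m-1,\qquad 2m+1=b_1<\ldots<b_m=4m-1 .
\]
A \emph{term} is a pair $(B,a)$, where $B$ is a block of depth $h\geq1$ and $a\in\{a_\nu,b_\nu\}$ for some $\nu$ not exceeding the rank of $B$. We put $\nu(a)=\nu$. If exactly $i$ entries precede $a$ in the list $a_1,b_1,a_2,b_2,\ldots$, then the \emph{weight} of the term is
\[
w(B,a)=2m\sum_{h'<h}d_{h'}+id_h .
\]
So the terms whose blocks contain a given level have distinct weights. They are ordered first by depth and then by the list. With $w_\infty=2m\sum_{h}d_h$, every term of depth $h$ satisfies
\begin{align}\label{eq:weights}
w(B,a)+d_h\leq w_\infty\leq w(B,a)+4md_h .
\end{align}

For a block $B$ and a leaf $\alpha\in\{0,1\}^J$, let
\[
\ell_B=\ell_{\min B},\qquad u_B(\alpha)=\ell_B+\sum_{j\geq\min B}\alpha_j\ell_j,\qquad v_B(\alpha)=\sum_{j>\max B}\alpha_j\ell_j .
\]
Our point set $P_{m,n}$ has one point for each leaf $\alpha$, with coordinates
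\begin{align}\label{eq:point}
x(\alpha)=\sum_{j\in J}\alpha_j\ell_j,\qquad y(\alpha)=\sum_{(B,a)}(-1)^{\nu(a)}\eps^{w(B,a)}\ell_B^{\mu-a}\big(u_B(\alpha)^a-v_B(\alpha)^a\big).
\end{align}
For small $\eps$ the $x$-coordinates are distinct, so $|P_{m,n}|=t_2(n^m)$. We identify points with leaves. In a comb,
\begin{align}\label{eq:dist}
x(\alpha^{t'})-x(\alpha^t)=(\tau_t+o(1))\ell_{j_t}\qquad\text{for }t<t'.
\end{align}

\section{Sign data}\label{sec:signs}

Throughout this section $C=(\alpha^0,\ldots,\alpha^r)$ is a comb in $P_{m,n}$ with $r\in\{4m,4m+1\}$ teeth, at levels $j_0<\ldots<j_{r-1}$. We write $W_t=(\ell_{j_0}\cdots\ell_{j_{t-1}})^{-1}$. We begin with a single power in \eqref{eq:point}.

\begin{proposition}\label{prop:tail}
Let $i\in J$, $\beta\in\{0,\ell_i\}$ and $1\leq a<r$, and put $\phi(\alpha)=\beta+\sum_{j\geq i}\alpha_j\ell_j$. Let $t$ be the number of teeth at levels before $i$, and let $s=r-t$. If $t=0$, then $\Delta_r(C;\phi^a)=0$. If $t\geq1$, then the following hold with $X=\ell_{j_{t-1}}$.
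\begin{enumerate}
\item[(a)] If $a\leq s$, then $\Delta_r(C;\phi^a)=(1+o(1))(-\tau_{t-1})^{s-a}\tau_0\cdots\tau_{t-1}X^{a-s}W_t$.
\item[(b)] If $a>s$, then $\Delta_r(C;\phi^a)=O(\ell_i^{a-s}W_t)$. If also $\beta=\ell_i$ and $s\geq1$, then it has absolute value $\Theta(\ell_i^{a-s}W_t)$ and sign $\tau_0\cdots\tau_{t-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\beta\leq\phi\leq3\ell_i$. The leaves $\alpha^t,\ldots,\alpha^r$ agree before level $i$, so on them $\phi=x-c$ for a constant $c$. This settles the case $t=0$. Let $t\geq1$, and note that $\ell_i=o(X)$.

By \eqref{eq:dist}, the summands of \eqref{eq:dd} belonging to $\alpha^0,\ldots,\alpha^{t-1}$ add up to $O(\ell_i^aX^{-s}W_t)$. The remaining summands form the $s$th divided difference of $(x-c)^aR(x)$ on $\alpha^t,\ldots,\alpha^r$, where $R(x)=\prod_{e<t}(x-x(\alpha^e))^{-1}$. By Fact~\ref{fact:dd}(a), their sum is
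\begin{align}\label{eq:leibniz}
\sum_{b=0}^{\min\{a,s\}}\binom ab(\xi-c)^{a-b}\frac{R^{(s-b)}(\xi)}{(s-b)!}
\end{align}
for some $\xi$ in the interval spanned by these points. In particular $\beta\leq\xi-c\leq3\ell_i$. The nearest pole of $R$ dominates its derivatives, so
\[
\frac{R^{(e)}(\xi)}{e!}=(1+o(1))\Big(\frac{-\tau_{t-1}}X\Big)^e\tau_0\cdots\tau_{t-1}W_t .
\]
Thus the summand of \eqref{eq:leibniz} with index $b$ is $O(\ell_i^{a-b}X^{b-s}W_t)$. In (a), the summand $b=a$ has the stated value and everything else is of smaller order. In (b), everything is $O(\ell_i^{a-s}W_t)$. If $\beta=\ell_i$ and $s\geq1$, then the summand $b=s$ has exactly this order and dominates the rest.
\end{proof}

Let $j^*$ be the level of the tooth of $C$ that is followed by exactly $2m$ teeth.

\begin{definition}
A term $(B,a)$ is \emph{active} for $C$ if $j^*\in B$ and one of the following holds:
\begin{enumerate}
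\item[(i)] $a$ is a low degree and at least $a$ teeth lie after $B$;
\item[(ii)] $a$ is a high degree and at most $a$ teeth lie in or after $B$.
\end{enumerate}
An active term is \emph{tight} if the number of teeth in question is exactly $a$. The active term of least weight is the \emph{leading term} of $C$.
\end{definition}

The leading term exists because $(\{j^*\},a_1)$ is active. We now show that it alone decides the sign.

\begin{proposition}\label{prop:sign}
Let $\eps$ be sufficiently small, and let $(B,a)$ be the leading term of $C$.
\begin{enumerate}
\item[(a)] If $a$ is high and $t$ teeth lie before $B$, then $\sgn\Delta_r(C)=(-1)^{\nu(a)}\tau_0\cdots\tau_{t-1}$.
\item[(b)] If $a$ is low and $t$ teeth lie in or before $B$, then
\[
\sgn\Delta_r(C)=-(-1)^{\nu(a)}(-\tau_{t-1})^{r-t-a}\tau_0\cdots\tau_{t-1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For a level $j$ put $G(j)=\ell_j^\mu\prod_{e<r}\max\{\ell_j,\ell_{j_e}\}^{-1}$. Then $G(j)=\ell_j^{\mu-(r-t)}W_t$ whenever $j_{t-1}\leq j\leq j_t$, where the first inequality is omitted for $t=0$ and the second for $t=r$. The exponent $\mu-(r-t)$ lies in $[-\mu,-\frac12]$ before $j^*$ and in $[\frac12,\mu]$ after $j^*$. Therefore
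\begin{align}\label{eq:G}
\eps^{\mu|\lambda(j)-\lambda(j^*)|}\leq G(j)/G(j^*)\leq\eps^{|\lambda(j)-\lambda(j^*)|/2}.
\end{align}
We say that a quantity has \emph{order $z$} if its absolute value is $\Theta(\eps^zG(j^*))$. It is \emph{negligible} if it is $O(\eps^{w_\infty}G(j^*))$.

Consider an arbitrary term $(B,a)$, of depth $h$ and weight $w$. Its contribution to $\Delta_r(C)$ is $(-1)^{\nu(a)}(E-E')$, where
\[
E=\eps^w\ell_B^{\mu-a}\Delta_r(C;u_B^a),\qquad E'=\eps^w\ell_B^{\mu-a}\Delta_r(C;v_B^a).
\]
Let $s$ be the number of teeth in or after $B$, and let $s'$ be the number of teeth after $B$. Proposition~\ref{prop:tail} with $i=\min B$, together with \eqref{eq:gaps}, gives
\begin{align}\label{eq:E}
E=O(\eps^wG(\min B)),\quad\text{with an extra factor $\eps^{g_h/2}$ if $a<s$.}
\end{align}
If $B$ contains the last level, then $E'=0$. Otherwise we apply the proposition with $i$ the successor of $\max B$. If some tooth lies before $i$, then $\ell_i\leq\ell_{\max B}\leq X$, and otherwise $E'=0$. Using $|\mu-a|\leq\mu$ and \eqref{eq:gaps}, we obtain
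\begin{align}\label{eq:E'}
E'=O(\eps^{w-d_h/20}G(\max B)),\quad\text{with an extra factor $\eps^{g_h/2}$ if $a>s'$.}
\end{align}
Note that $w+g_h/4-d_h/20\geq w_\infty$ by \eqref{eq:weights}.

\case{1} $j^*\notin B$.

By \eqref{eq:gaps} and \eqref{eq:G}, both $G(\min B)$ and $G(\max B)$ are at most $\eps^{g_h/4}G(j^*)$. Hence $E$ and $E'$ are negligible.

\case{2} $j^*\in B$.

Now $s\geq2m+1$ and $s'\leq2m$. By \eqref{eq:E}, the part $E$ is negligible unless $a\geq s$, that is, unless the term is high and active. In that event Proposition~\ref{prop:tail} gives $|E|=\Theta(\eps^wG(\min B))$. By \eqref{eq:E'}, the part $E'$ is negligible unless $a\leq s'$, that is, unless the term is low and active. In that event $|E'|=\Theta(\eps^w(\ell_B/\ell_j)^{\mu-a}G(j))$, where $j$ is the level of the last tooth in $B$. So by \eqref{eq:gaps} and \eqref{eq:G}, an active term has exactly one part that is not negligible, and the order of this part is within $d_h/20$ of $w$.

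\medskip
Now let $(B,a)$ be the leading term. Every other active term has weight at least $w+d_h$ and depth at least $h$, and also $w_\infty\geq w+d_h$. The number of terms does not depend on $\eps$. Hence the non-negligible part of the leading term dominates $\Delta_r(C)$, and its sign is given by Proposition~\ref{prop:tail}.
\end{proof}

We fix $\eps$ so small that Proposition~\ref{prop:sign} holds for all combs. Only the following two consequences will be used.

\begin{proposition}\label{prop:two}
Let $C$ be a comb with $4m$ teeth.
\begin{enumerate}
\item[(a)] Suppose that $C'$ is a comb obtained from $C$ by adding a new first tooth of side $\tau$. Then $\sgn\Delta_{4m+1}(C')=\tau\sgn\Delta_{4m}(C)\neq0$.
\item[(b)] Suppose that all teeth of $C$ have side $\tau$ and that the leading term is tight. Then $\sgn\Delta_{4m}(C)$ equals $(-1)^\nu\tau$ if this term has degree $b_\nu$, and $-(-1)^\nu\tau$ if it has degree $a_\nu$.
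\end{enumerate}
\end{proposition}

\begin{proof}
In (a), the two combs have the same level $j^*$ and the same active low terms. A block containing $j^*$ and the first tooth of $C$ has at least $4m>b_m$ teeth in or after it in both combs. Any other block containing $j^*$ has the same number of such teeth in both. So the active high terms agree as well, and the two combs have the same leading term. The formulas of Proposition~\ref{prop:sign} then differ by the factor $\tau$.

In (b), if the leading term has degree $a$, then $t=4m-a$ in both formulas of Proposition~\ref{prop:sign}. This number is odd.
\end{proof}

\section{Pre-processing}\label{sec:pre}

We first show that a monotone subset of $P_{m,n}$ is essentially a comb.

\begin{lemma}\label{lem:comb}
If $H\subseteq P_{m,n}$ is both $4m$- and $(4m+1)$-monotone, then $H$ contains a comb with at least $|H|/2^{4m}$ leaves.
\end{lemma}

\begin{proof}
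Suppose that some branching vertex of the auxiliary tree of $H$ has at least $2^{4m}$ leaves on each side. By Fact~\ref{fact:comb}, each side contains a comb with $4m$ teeth, and $\Delta_{4m}$ has the same sign on these two combs. Extend each of them by a first tooth taken from the other side. The two new teeth have opposite sides. By Proposition~\ref{prop:two}(a), the extended combs have opposite signs of $\Delta_{4m+1}$, a contradiction. The second part of Fact~\ref{fact:comb} now applies.
\end{proof}

The rest of the section prepares the upper bounds.

\begin{proof}[Proof of Proposition~\ref{prop:lac}]
Let $\ell=\ES^{\lac}_{k-1}(n)$, and let $A_0$ be a $k$-generic set of at least $2\cdot4^{2\ell}\cdot2^{(2\ell)^k}$ points. We choose points $p_1,\ldots,p_{2\ell}$ and sets $A_0\supset A_1\supset\ldots\supset A_{2\ell}$ as follows.

Divide the interval spanned by $x(A_{t-1})$ into four equal parts, and let $A'$ consist of the points in the most populated part. One of the two extreme points of $A_{t-1}$ has horizontal distance from $A'$ at least twice the length of that part. Call it $p_t$. Classify the points $q\in A'$ by the signs of $\Delta_k(K\cup\{q\})$ for all $K\in\{p_1,\ldots,p_t\}^{(k)}$ containing $p_t$, and let $A_t$ be the largest class. Altogether we lose a factor of at most $4^{2\ell}2^{(2\ell)^k}$, so every $A_t$ has at least two points.

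Fix $q\in A_{2\ell}$. At least $\ell$ of the points $p_t$ lie on the same side of $q$. Let $S$ be a set of $\ell$ such points. A translation and a reflection in a vertical line preserve monotonicity, so we may assume that $x(q)=0$ and $q<S$. Then $S$ is lacunary, and its points were chosen from right to left. By construction, the sign of $\Delta_k$ on a tuple of $S$ does not change when its leftmost point is replaced by $q$.

By Fact~\ref{fact:dd}(c), the set $\{(x(p),y_{\{q\}}(p)):p\in S\}$ is lacunary and $(k-1)$-generic. It therefore has a $(k-1)$-monotone subset of size $n$, and the corresponding subset of $S$ is $k$-monotone.
\end{proof}

We call a point $p$ a \emph{tooth with handle $G$} if $p<G$ or $G<p$, and the numbers $\Delta_r(\{p\}\cup Q)$ with $Q\in G^{(r)}$ are all positive or all negative. The next lemma says that if no tooth has a large handle, then we can make both ends of a tuple irrelevant.

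\begin{lemma}\label{lem:tooth}
Let $r\geq3$, and let $S$ be a lacunary $r$-generic set with $|S|\geq K$. Then one of the following holds:
\begin{enumerate}
\item[(1)] $S$ contains a tooth together with a handle of size at least $|S|/(r4^{r+1}K^{r+1})$.
\item[(2)] There is a subset $\{p_1,\ldots,p_K\}$ of $S$ in which the sign of $\Delta_r$ does not change when the first point of a tuple is replaced by $p_1$ and the last by $p_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (1) fails, and put $M=r4^r$. Choose subsets $I_1<\ldots<I_K$ of $S$, each of size $N=\lfloor|S|/K\rfloor\geq|S|/(2K)$. Every handle in $S$ then has fewer than $N/(2MK^r)$ points.

Fix $t\geq2$ and a set $U\subseteq S$ of $r-1$ points with $I_t<U$, and write $\rho=y_U$. Let $Z$ be the interval spanned by $\rho(I_1\cup\ldots\cup I_{t-1})$. We claim that
\begin{align}\label{eq:few}
|\{q\in I_t:\rho(q)\in Z\}|<N/(2K^r).
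\end{align}
Since $S$ is $r$-generic, $\rho$ is injective by Fact~\ref{fact:dd}(b). So we may assume that $Z$ has positive length, say $2M\theta$. Divide $Z$ into $M$ intervals of length $2\theta$. Let $c$ be the center of one of them, and let $G$ be the set of points $q\in I_t$ with $\rho(q)$ in that interval. There is a point $p\in I_1\cup\ldots\cup I_{t-1}$ with $|\rho(p)-c|\geq M\theta$. To prove \eqref{eq:few}, it suffices to show that $p$ is a tooth with handle $G$.

Put $z(q)=(\rho(q)-c)\prod_{u\in U}(x(q)-x(u))$ and $\Pi=\prod_{u\in U}x(u)$. By Fact~\ref{fact:dd}(c), the functions $z$ and $y$ differ by a polynomial of degree less than $r$. Hence, for $Q\in G^{(r)}$,
\begin{align}\label{eq:lagrange}
\Delta_r(\{p\}\cup Q)\prod_{q\in Q}(x(p)-x(q))=z(p)-\sum_{q\in Q}z(q)\prod_{q'\in Q\setminus\{q\}}\frac{x(p)-x(q')}{x(q)-x(q')} .
\end{align}
Since $S$ is lacunary, we have $|z(p)|\geq2^{1-r}M\theta\Pi$ and $|z(q)|\leq\theta\Pi$ for $q\in G$. Moreover, each fraction in \eqref{eq:lagrange} has absolute value at most $x(q')/|x(q)-x(q')|\leq2$. The sum therefore has absolute value at most $r2^{r-1}\theta\Pi<|z(p)|$. So the sign of $\Delta_r(\{p\}\cup Q)$ does not depend on $Q$, and \eqref{eq:few} follows.

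Now choose $p_t\in I_t$ uniformly and independently. For indices $2\leq t<t_1<\ldots<t_{r-1}$ and $U=\{p_{t_1},\ldots,p_{t_{r-1}}\}$, the event $\rho(p_t)\in Z$ has probability less than $1/(2K^r)$. With probability greater than $1/2$, none of these events occurs. In that case the sign of
\[
\Delta_r(\{p_{t'},p_t\}\cup U)=\frac{\rho(p_t)-\rho(p_{t'})}{x(p_t)-x(p_{t'})}
\]
is the same for all $t'<t$. So the first point of any tuple may be replaced by $p_1$.

Finally, the map $(x,y)\mapsto(1/x,\,y/x^{r-1})$ reverses the order of $S$ and preserves lacunarity. By \eqref{eq:dd}, it multiplies $\Delta_r(Q)$ by $(-1)^r\prod_{q\in Q}x(q)$, so it also preserves teeth and handles. The same argument thus shows that, with probability greater than $1/2$, the last point of any tuple may be replaced by $p_K$. Some choice has both properties, which gives (2).
\end{proof}

\section{Main proof}\label{sec:main}

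We start with the key property of the blocks in Subsection~\ref{subsec:constr}.

\begin{lemma}\label{lem:cut}
Consider a $4m$-monotone comb in $P_{m,n}$ whose teeth all have the same side, and let $Y$ be the set of their levels. Let $1\leq\nu\leq m$. Let $A$ be a block whose depth $h$ is divisible by $n^{\nu-1}$, and let $T\subseteq A$ be a block of depth $h+n^{\nu-1}$. If $|T\cap Y|\geq4m$, then $|(A\setminus T)\cap Y|<8m$.
\end{lemma}

\begin{proof}
Suppose not. Any $4m$ levels of $A\cap Y$ determine, together with the tip, a comb with $4m$ teeth. No term whose block contains $A$ is active for such a comb. We will find two such combs with opposite signs.

\case{1} $\nu=1$.

Here $A$ is the union of two blocks $B<B'$ of depth $h+1$, and each contains at least $4m$ levels of $Y$. First choose $a_1$ levels in $B'$ and the others in $B$. Then $j^*\in B$, and the leading term is $(B,a_1)$. Next choose $b_1$ levels in $B'$ and the others in $B$. Then $j^*\in B'$, the term $(B',a_1)$ is not active, and the leading term is $(B',b_1)$. Both leading terms are tight, so the signs are opposite by Proposition~\ref{prop:two}(b).

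\medskip
In the remaining cases $\nu\geq2$. Then $T$ has rank at least $\nu$, while every block strictly between $T$ and $A$ has rank at most $\nu-1$.

\case{2} $\nu\geq2$ and at least $4m$ levels of $A\cap Y$ lie after $T$.

For $a\in\{a_\nu,a_{\nu-1}\}$, choose $a$ of these levels and $4m-a$ levels in $T$. Then $j^*\in T$, and the term $(T,a)$ is active. So the block $B$ of the leading term satisfies $T\subseteq B\subsetneq A$. All $4m$ teeth lie in or after $B$, so the leading term is low. At most $a$ teeth lie after $B$, so its degree is at most $a$.

A term of degree less than $a$ needs a block of rank at least $\nu$. If $B$ is such a block, then $B=T$, and the term has larger weight than $(T,a)$. Hence the leading term has degree exactly $a$, and it is tight. By Proposition~\ref{prop:two}(b), the choices $a=a_\nu$ and $a=a_{\nu-1}$ give opposite signs.

\case{3} $\nu\geq2$ and at least $4m$ levels of $A\cap Y$ lie before $T$.

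For $b\in\{b_\nu,b_{\nu-1}\}$, choose $4m-b$ of these levels and $b$ levels in $T$. Then $j^*\in T$, and the term $(T,b)$ is active. Again the block $B$ of the leading term satisfies $T\subseteq B\subsetneq A$. No tooth lies after $B$, so the leading term is high. At least $b$ teeth lie in $B$, so its degree is at least $b$. As in Case 2, a larger degree would force $B=T$ and a weight larger than that of $(T,b)$. Hence the leading term has degree $b$ and is tight, and the two choices of $b$ give opposite signs.
\end{proof}

\begin{theorem}\label{th:lower}
For every $m\geq1$ there is a constant $C$ such that, for all $n\geq2$, the set $P_{m,n}$ has no $(4m+1)$-monotone subset of size $Cn$.
\end{theorem}

\begin{proof}
Let $H\subseteq P_{m,n}$ be $(4m+1)$-monotone. Apply Proposition~\ref{prop:half}(a) and then Lemma~\ref{lem:comb}, and keep the teeth of the more popular side. This gives a comb as in Lemma~\ref{lem:cut} whose set of levels $Y$ satisfies $|H|\leq 2^{4m+3}(|Y|+1)$. It remains to bound $|Y|$.

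For $0\leq\nu\leq m$, consider the blocks $A$ whose depth $h<D$ is divisible by $n^\nu$. Let $L_\nu$ be the maximum, over such $A$, of the number of blocks of depth $h+n^\nu$ that lie in $A$ and meet $Y$. Then $L_0\leq2$ and $L_m=|Y|$. We claim that
\begin{align}\label{eq:rec}
L_\nu\leq4mL_{\nu-1}+8mn\qquad\text{for }1\leq\nu\leq m.
\end{align}

Fix $A$, and form $Y'$ by choosing one level of $Y$ from each of the blocks being counted. We descend from $A$ in steps of depth $n^{\nu-1}$. If one of the blocks that are one step below the current block contains at least $4m$ levels of $Y'$, we move to it. By Lemma~\ref{lem:cut}, this discards fewer than $8m$ levels of $Y'$. If there is no such block, we stop, and the current block contains at most $4mL_{\nu-1}$ levels of $Y'$. We stop after fewer than $n$ moves, because a block of depth $h+n^\nu$ contains at most one level of $Y'$. This proves \eqref{eq:rec}, and induction gives $|Y|\leq(12m)^mn$.
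\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lac}]
Put $K=\ES^{\lac}_{r-2}(n)+2$ and $F=r4^{r+1}K^{r+1}$. It suffices to show that a lacunary $r$-generic set $S$ with $|S|\geq F^{4n}$ has an $r$-monotone subset of size $n$. Apply Lemma~\ref{lem:tooth} to $S$. Whenever (1) holds, record the tooth and apply the lemma again to its handle. This can be done $4n$ times unless (2) occurs.

\case{1} We record $4n$ teeth.

Some $n$ of them lie on the same side of their handles and have the same sign. In any $r+1$ of these points, the one recorded first has the other $r$ in its handle. So the $n$ points form an $r$-monotone set.

\case{2} Statement (2) holds at some step.

Let $U=\{p_1,p_K\}$. By Fact~\ref{fact:dd}(c), the points $(x(p_t),y_U(p_t))$ with $1<t<K$ form a lacunary $(r-2)$-generic set. It has an $(r-2)$-monotone subset of size $n$. Let $H$ be the corresponding subset of $S$. Take an $(r+1)$-tuple in $H$, and let $Q$ consist of its $r-1$ middle points. By (2), the tuple has the same sign as $\Delta_r(Q\cup U)=\Delta_{r-2}(Q;y_U)$. Hence $H$ is $r$-monotone.
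\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:four} and~\ref{th:general}]
By \eqref{eq:ES}, we have $\log\ES_1^{\lac}(n)=O(\log n)$ and $\log\ES_2^{\lac}(n)=O(n)$. Theorem~\ref{th:lac} then gives, by induction on $r$,
\[
\log\ES_r^{\lac}(n)=\begin{cases}O(n^{r/2}),&r\text{ even},\\ O(n^{(r-1)/2}\log n),&r\text{ odd}.\end{cases}
\]
Taking $r=k-1$ and applying Proposition~\ref{prop:lac} yields the upper bounds in both theorems.

For the lower bound in Theorem~\ref{th:four}, start with a set of two points and apply Lemma~\ref{lem:four} $n$ times with $R=n$. The resulting set $P$ has $2^{n^n}$ points and satisfies $L(P)<4n$. By two applications of Proposition~\ref{prop:half}(a), it has no $4$-monotone subset of size $16n$. Thus
\[
\ES_4(16n)>2^{n^n}=t_2(n\log n).
\]
By \eqref{eq:up}, the bound $t_2(cn\log n)$ extends to every $k\geq4$.

Finally, let $k\geq5$ and $m=\lfloor(k-1)/4\rfloor$. Since $|P_{m,n}|=t_2(n^m)$, Theorem~\ref{th:lower} and \eqref{eq:up} give $\ES_k(8Cn)>t_2(n^m)$. This is the remaining bound in Theorem~\ref{th:general}.
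\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} A. Adibelli and I. Tomon, \emph{Ramsey theory of low-degree semialgebraic relations}, arXiv:2602.18316 (2026).

\bibitem{Ba} M. Balko, \emph{Ramsey numbers and monotone colorings}, J. Combin. Theory Ser. A \textbf{163} (2019), 34--58.

\bibitem{BMP} I. B\'ar\'any, J. Matou\v{s}ek and A. P\'or, \emph{Curves in $\mathbb R^d$ intersecting every hyperplane at most $d+1$ times}, J. Eur. Math. Soc. \textbf{18} (2016), 2469--2482.

\bibitem{BM} B. Bukh and J. Matou\v{s}ek, \emph{Erd\H{o}s--Szekeres-type statements: Ramsey function and decidability in dimension 1}, Duke Math. J. \textbf{163} (2014), 2243--2270.

\bibitem{CP} W. Chen and C. Pohoata, \emph{Above and below}, arXiv:2605.27061 (2026).

\bibitem{CFPSS} D. Conlon, J. Fox, J. Pach, B. Sudakov and A. Suk, \emph{Ramsey-type results for semi-algebraic relations}, Trans. Amer. Math. Soc. \textbf{366} (2014), 5043--5065.

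\bibitem{EM} M. Eli\'a\v{s} and J. Matou\v{s}ek, \emph{Higher-order Erd\H{o}s--Szekeres theorems}, Adv. Math. \textbf{244} (2013), 1--15.

\bibitem{EMRS} M. Eli\'a\v{s}, J. Matou\v{s}ek, E. Rold\'an-Pensado and Z. Safernov\'a, \emph{Lower bounds on geometric Ramsey functions}, SIAM J. Discrete Math. \textbf{28} (2014), 1960--1970.

\bibitem{EHR} P. Erd\H{o}s, A. Hajnal and R. Rado, \emph{Partition relations for cardinal numbers}, Acta Math. Acad. Sci. Hungar. \textbf{16} (1965), 93--196.

\bibitem{ER} P. Erd\H{o}s and R. Rado, \emph{Combinatorial theorems on classifications of subsets of a given set}, Proc. London Math. Soc. (3) \textbf{2} (1952), 417--439.

\bibitem{ES} P. Erd\H{o}s and G. Szekeres, \emph{A combinatorial problem in geometry}, Compositio Math. \textbf{2} (1935), 463--470.

\bibitem{JT} Z. Jin and I. Tomon, \emph{Ramsey numbers of semi-algebraic and semi-linear hypergraphs}, J. Combin. Theory Ser. B \textbf{163} (2023), 54--82.

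\bibitem{Sa} M. Sales, \emph{On the Ramsey numbers of daisies II}, arXiv preprint (2022).

\bibitem{Suk} A. Suk, \emph{A note on order-type homogeneous point sets}, Mathematika \textbf{60} (2014), 37--42.

\end{thebibliography}

\end{document}
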